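\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{theo}{Theorem}
\numberwithin{equation}{section}

\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Cokernels and totally symmetric plane partitions]{The Smith normal form behind the $q$-enumeration of totally symmetric plane partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The orbit generating function of totally symmetric plane partitions in an
$n\times n\times n$ box is a Pfaffian. We determine the Smith normal form of
the underlying matrix over $\Q[q,q^{-1}]$ for all $n$. For even $n$ we
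determine its cokernel over $\Z[q,q^{-1}]$, and find that it has the form
predicted by Kuperberg. The method is to account for the cyclotomic factors by
constructing kernel vectors at roots of unity, and it rests on a hidden
symmetry of order three. We do not use the $q$-TSPP theorem of Koutschan,
Kauers and Zeilberger. It comes out along the way, with a short proof that
needs no computer. The method also gives the Kasteleyn cokernel for ordinary
plane partitions in an arbitrary box.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A first example}
\label{example}
We write $[k]=(1-q^k)/(1-q)$, $[k]!=[1][2]\cdots[k]$ and
$(y;q)_k=\prod_{i=0}^{k-1}(1-yq^i)$. Moreover, $\qb{i}{j}$ is the $q$-binomial
coefficient, $\Phi_d$ is the $d$-th cyclotomic polynomial in $q$, and
$x_+=\max(x,0)$. The symbol $\doteq$ means equality up to a sign and a power of
$q$.

Let $(y;q)_{a+b}=\sum_k h_ky^k$ and $H(a,b,c)=(h_{a-c+1+i+j})_{0\le i,j<c}$. By
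the dual Jacobi-Trudi identity, $\det H(a,b,c)$ is, up to a sign and a power of
$q$, the generating function of plane partitions in an $a\times b\times c$ box.
This generating function is monic of degree $abc$. MacMahon's theorem says that
it equals
\begin{equation}
\label{macmahon}
\frac{G(a)\,G(b)\,G(c)\,G(a+b+c)}{G(a+b)\,G(a+c)\,G(b+c)},
\qquad G(x)=\prod_{j=0}^{x-1}[j]!.
\end{equation}
We prove this by explaining the zeros in $q$.

Fix $d\ge2$. Write $a=a_1d+a_0$ with $0\le a_0<d$, do the same for $b$ and $c$,
and put $s=a_0+b_0+c_0$. The exponent of $\Phi_d$ in $G(x)$ is
$\sum_{k\ge1}(x-kd)_+$, which grows by $x$ when $x$ grows by $d$. Hence the
exponent of $\Phi_d$ in \eqref{macmahon} depends only on $a_0,b_0,c_0$, and it is
$$
\mu_d=(s-d)_++(s-2d)_+-(a_0+b_0-d)_+-(a_0+c_0-d)_+-(b_0+c_0-d)_+ .
$$
In other words, $\mu_d=0$ unless $d<s<2d$, and in that case $\mu_d$ is the
least distance from one of $a$, $b$, $c$, $a+b+c$ to a multiple of $d$.

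Now let $q$ be a primitive $d$-th root of unity and let $d<s<2d$. With $Y=y^d$
we have $(y;q)_d=1-Y$. There is a polynomial $P\ne0$ of degree at most $c_1$
such that $(1-Y)^{a_1+b_1+1}P(Y)$ contains none of
$Y^{a_1+1},\dots,Y^{a_1+c_1}$, since these are only $c_1$ conditions. Multiply
this product by any polynomial $g(y)$ of degree less than $\min(a_0,s-d)$ that
is divisible by
$$
y^{(a_0+c_0-d)_+}\,(y;q)_{(a_0+b_0-d)_+}.
$$
The result has the form $(y;q)_{a+b}\,v(y)$ with $\deg v<c$, and it contains
none of $y^a,\dots,y^{a+c-1}$. So the coefficients of $v$, read backwards, form
a kernel vector of $H(a,b,c)$. The admissible $g$ form a space of dimension
$\mu_d$. Therefore $\Phi_d^{\mu_d}$ divides the determinant. As
\eqref{macmahon} has degree $abc$, MacMahon's theorem follows. We also learn
that the corank of $H(a,b,c)$ modulo $\Phi_d$ is exactly $\mu_d$.

\subsection{The method}
Fischer \cite{fischer} proved a refinement of the Bender-Knuth
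(ex-)Con\-jec\-ture by explaining the zeros of an enumeration polynomial in an
integer parameter. She named multiple zeros as a limitation of her method. The
example follows her plan, but in the variable $q$, and it explains a multiple
zero by the dimension of a vector space. There are three steps.

\begin{enumerate}
\item {\bf Extension of the matrix.} We regard the matrix of the problem as a
truncation of an operator on rational functions in $y$.

\item {\bf A determinant of known degree.} We express the generating function,
whose degree is evident, through a determinant of this operator.

\item {\bf Kernel vectors at roots of unity.} If $q$ has order $d$, we look for
kernel vectors of the form $P(y^d)g(y)$. The factor $P$ solves an interpolation
problem that does not involve $q$, and $g$ runs through a space whose dimension
we can count.
\end{enumerate}

Finding factors of a determinant through kernel vectors is a standard device,
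see \cite[Sec.~2.4]{kratt}. The use of $(y;q)_d=1-y^d$ in the example imitates
the use of the Frobenius map for the syzygies of $x^a,y^b,(x+y)^c$ in positive
characteristic, which were determined by Han \cite{han}. The connection of that
problem with plane partitions is due to Li and Zanello \cite{lizanello}.

\subsection{A refinement of the $q$-TSPP theorem}
A totally symmetric plane partition (TSPP) in the $n\times n\times n$ box is
determined by its set of $S_3$-orbits of cubes. This set is an order ideal in
$\{(i,j,k):1\le i\le j\le k\le n\}$, ordered componentwise. Let $T_n$ be the
generating function of these ideals by size. Andrews and Robbins conjectured
(see \cite{stanley}) that
\begin{equation}
\label{qtspp}
T_n=\prod_{1\le i\le j\le k\le n}\frac{[i+j+k-1]}{[i+j+k-2]}.
\end{equation}
Okada \cite{okada} reduced the conjecture to the evaluation of a Pfaffian, and
of a determinant. Stembridge \cite{stem} proved the case $q=1$, and Andrews,
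Paule and Schneider \cite{aps} gave a computer-assisted proof of that case.
Formula \eqref{qtspp} was the last open one among the conjectures on symmetry
classes in \cite{stanley}. It was proved by Koutschan, Kauers and Zeilberger
\cite{kkz} by a very large computation with holonomic recurrences. We know of
no other proof.

A determinant is a coarse invariant of a matrix, and the cokernel is a finer
one. Questions about the cokernels of the matrices that count plane partitions
appear in Propp's list of problems \cite{propp}. Kuperberg \cite{kuperberg}
conjectured that the product formulas for the $q$-enumerated symmetry classes
lift to cokernels: the matrices should have Smith normal forms over
$R=\Z[q,q^{-1}]$, with products of cyclotomic polynomials as entries. Since $R$
is not a principal ideal domain, the existence of such a form is part of the
claim. Kuperberg considers both Kasteleyn matrices and lattice path matrices.
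We work with the latter throughout.

The matrix for TSPPs is as follows. For $0\le i,j<n$ let
$$
B_{ij}=q^{i+1+\binom{j+1}{2}}\qb{i}{j},\qquad
U_{ij}=(-1)^{i+j}\sgn(i-j),\qquad u_i=(-1)^i,
$$
and put
$$
K_n=\begin{pmatrix}U&B+uu^t\\-B^t-uu^t&-U\end{pmatrix}.
$$
Then $\Pf K_n=\pm T_n$, see Lemma~\ref{pfaffian}.

Let $p(m)$ be the number of partitions of $m$ into parts $2$ and $3$, so that
$p(m)=0$ for $m<0$. For $d\ge2$ write $n=ad+r$ with $0\le r<d$, and set
\begin{equation}
\label{data}
e_n=\min(r,d-1-r),\qquad m_n=3e_n-d-1,\qquad p=p(m_n).
\end{equation}
We define a partition $\lambda_d(n)$ by
$$
\lambda_d(n)=
\begin{cases}
(1^p)&\text{if $n$ is even or $d$ is odd,}\\
(a)&\text{if $n$ is odd, $d$ is even, $r<d/2$ and $p=0$,}\\
(a+1,1^{p-1})&\text{if $n$ is odd, $d$ is even, $r<d/2$ and $p>0$,}\\
(a+1,1^{p})&\text{if $n$ is odd, $d$ is even and $r\ge d/2$.}
\end{cases}
$$
Let $f_i=\prod_{d\ge2}\Phi_d^{\lambda_d(n)_i}$, where missing parts count as
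zero. Clearly $f_{i+1}$ divides $f_i$.

\begin{theo}
\label{main}
\begin{enumerate}
\item[(a)] For every $n$, the Smith normal form of $K_n$ over $\Q[q,q^{-1}]$
has the entries $f_1,f_1,f_2,f_2,\dots,f_n,f_n$.
\item[(b)] For even $n$, the cokernel of $K_n$ over $R=\Z[q,q^{-1}]$ is
isomorphic to $\bigoplus_{i\ge1}(R/f_i)^2$.
\end{enumerate}
\end{theo}

For instance, $n=3$ gives $f_1=\Phi_2^2\Phi_4\Phi_6\Phi_8$ and $f_2=1$. For
$n=8$ we get
$$
f_1=\Phi_{14}\Phi_{15}\cdots\Phi_{21}\Phi_{23},\qquad f_2=\Phi_{17},\qquad f_3=1.
$$
In this case the cokernel at $q=1$ is $(\Z/14858)^2\oplus(\Z/17)^2$, and there
are $14858\cdot17=252586$ TSPPs.

We prove \eqref{qtspp} from scratch on the way to Theorem~\ref{main}. That
formula is of course not new, but the theorem depends on the kernel vectors
that our proof produces. The argument for part (b) also applies to the example.

\begin{theo}
\label{box}
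Name the sides of a box so that $c\le a$, and let $g_i$ be the product of all
$\Phi_d$ with $\mu_d\ge i$. The cokernel of $H(a,b,c)$ and the module
$\bigoplus_{i\ge1}R/g_i$ are isomorphic after localization at any maximal ideal
of $R$. In particular, the cokernel at $q=1$ is the group
$\bigoplus_{i\ge1}\Z/g_i(1)$.
\end{theo}

By the equivalence of Gessel-Viennot and Kasteleyn-Percus matrices
\cite{kuperberg}, this group is the Kasteleyn cokernel of the hexagon with
sides $a,b,c$.

\subsection{Open ends and plan of the paper}
We do not settle all of Kuperberg's conjecture. For odd $n$ we obtain the
normal form only with rational coefficients, Theorem~\ref{box} is only local
over $R$, and the remaining symmetry classes are not treated.

Section~\ref{extension} contains Step~1 for TSPPs and the hidden symmetry.
Section~\ref{determinant} contains Step~2. Step~3 is carried out in
Section~\ref{zeros}, which ends with the proof of \eqref{qtspp}. In
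Section~\ref{rational} we prove Theorem~\ref{main}(a), and in
Section~\ref{integral} we prove Theorem~\ref{main}(b) and Theorem~\ref{box}.
Section~\ref{final} returns to a question from \cite{fischer}.

\section{From totally symmetric plane partitions to rational functions}
\label{extension}

The first lemma is a variant of the Pfaffian formulas of Okada \cite{okada} and
Stembridge \cite{stempf}. We include the proof to fix the conventions.

\begin{lem}
\label{pfaffian}
$\Pf K_n=\pm T_n$.
\end{lem}

{\it Proof.} Given an order ideal, let $\rho^{(i)}_s$ be the number of its
elements of the form $(i,i+s-1,k)$. This identifies the ideals with the
sequences of strict partitions $\rho^{(1)},\rho^{(2)},\dots$ such that
$\rho^{(1)}_1\le n$ and $\rho^{(i+1)}_s\le\rho^{(i)}_{s+1}$. Encode a non-empty
strict partition $\rho$ by a path that starts at $(0,\rho_1-1)$ and descends to
height $0$. The step from height $t$ to height $t-1$ moves one unit to the
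right if $t$ is a part, and is vertical otherwise. The inequalities say that
the paths do not meet. The paths from $(0,i)$ to $(j,0)$ have generating
function $B_{ij}$. By the Lindstr\"om-Gessel-Viennot lemma, $T_n$ is the sum of
all minors $\det B_{I,J}$, including the empty one.

In both blocks of $K_n$, multiply row $i$ and column $i$ by $(-1)^i$. Then
reverse the order of the first $n$ indices. We obtain $E+B'$, where the
alternating matrix $E$ has all entries above the diagonal equal to $1$, and
$B'$ is built from the entries $(-1)^{i+j}B_{ij}$. By
\cite[Lemma~4.2]{stempf},
$$
\Pf(E+B')=\sum_{S}(-1)^{\Sigma S-|S|/2}\Pf(B'_S)\Pf(E_{S^c}),
$$
where $S$ runs over the subsets of $\{1,\dots,2n\}$ of even size and $\Sigma S$
is the sum of the elements of $S$. Every $\Pf(E_{S^c})$ is $1$. Suppose that
$S$ consists of the indices $I$ in the first block and $J$ in the second. The
term vanishes unless $|I|=|J|$. In that case the sign is
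$(-1)^{\Sigma I+\Sigma J}$, and $\Pf(B'_S)$ is the same sign times
$\det B_{I,J}$. \qed

\medskip

Let $q$ be a non-zero element of a field of characteristic zero. It may be an
indeterminate or a root of unity. Extend $(y;q)_l$ to negative $l$ by the rule
$(y;q)_{l+1}=(1-yq^l)(y;q)_l$. Let $M$ be the span of the rational functions
$$
E_{k,l}=\frac{y^k}{(y;q)_l},\qquad k,l\in\Z .
$$
A non-zero $f\in M$ has three pole orders. We let $\alpha(f)$ be minus the
order of $f$ at $y=0$. We let $\beta(f)$ be the least $l$ such that $(y;q)_lf$
is a Laurent polynomial. Finally, $\gamma(f)=1+\deg f$, where the degree of a
rational function is its pole order at infinity. All three are $-\infty$ for
$f=0$. Let $M(i,j,l)$ be the space of all $f$ with $\alpha(f)\le i$,
$\beta(f)\le j$ and $\gamma(f)\le l$. It has the basis $E_{k,j}$,
$-i\le k<j+l$, so its dimension is $(i+j+l)_+$.

We define three invertible operators on $M$ by
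$$
\sigma_0f=\frac{f(y)}{y},\qquad
\sigma_1f=\frac{1-y/q}{q}\,f(y/q),\qquad
\sigma_2f=\frac{-y}{1-y}\,f(qy).
$$
They send $E_{k,l}$ to $E_{k-1,l}$, $q^{-1-k}E_{k,l-1}$ and $-q^kE_{k+1,l+1}$,
respectively. With indices modulo $3$, they satisfy
\begin{equation}
\label{torus}
\sigma_{i+1}\sigma_i=q\,\sigma_i\sigma_{i+1},\qquad
\sigma_0\sigma_1\sigma_2=-q^{-2}.
\end{equation}
The next operator is a $q$-analog of the classical substitution
$f\mapsto\frac1{1-y}f(\frac1{1-y})$.

\begin{lem}
\label{rotation}
There is a linear operator $A$ on $M$ with
$$
AE_{k,l}=c_{k,l}\,E_{-l,\,k+1-l},\qquad c_{k,l}=(-1)^lq^{k-kl+l(l-1)/2}.
$$
It satisfies $A\sigma_i=\sigma_{i+1}A$ and $A^3=-q^{-1}$. Moreover
$\alpha(Af)=\beta(f)$, $\beta(Af)=\gamma(f)$ and $\gamma(Af)=\alpha(f)$.
\end{lem}

{\it Proof.} For fixed $l$ the $E_{k,l}$ are linearly independent. Hence all
linear relations among the $E_{k,l}$ follow from
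$E_{k,l}=E_{k,l+1}-q^lE_{k+1,l+1}$. We have
$$
c_{k+1,l}=q^{1-l}c_{k,l},\qquad c_{k,l+1}=-q^{l-k}c_{k,l}.
$$
So $A$ turns the relation with index $(k,l)$ into a multiple of the relation
with index $(-l-1,k-l)$, and $A$ is well defined. The same two recursions give
$A\sigma_i=\sigma_{i+1}A$. Thus $A^3$ commutes with the $\sigma_i$. Since $M$
is generated from $1$ by $\sigma_0^{\pm1}$ and $\sigma_1^{\pm1}$, and since
$A^31=-q^{-1}$, we get $A^3=-q^{-1}$. Finally, $A$ maps the basis of $M(i,j,l)$
into $M(j,l,i)$. As $A$ is invertible and the dimensions agree, it maps the
first space onto the second. \qed

\medskip

The operator that extends our matrix is
$$
\Omega=(1+\sigma_1)+(1+q\sigma_0)A .
$$
For a Laurent polynomial $v$ we also put
$$
L(v)=\big((1+\sigma_1)v\big)(-q)=v(-q)+2q^{-1}v(-1).
$$
One computes
\begin{equation}
\label{three}
\Omega y^{-1}=3y^{-1},\qquad L(y^{-1})=-3q^{-1}.
\end{equation}
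The space $M(1,0,n)$ has the basis $y^{-1},1,\dots,y^{n-1}$, and
$\alpha(\Omega v)\le1$ for all its elements $v$. Let $W_n$ be the subspace on
which $\Omega v$ has no pole at $0$. By \eqref{three} it has a basis of the
form $y^i+\text{const}\cdot y^{-1}$, $0\le i<n$. We identify column vectors of
length $n$ with polynomials of degree less than $n$, and with power series
modulo $y^n$. For $v\in W_n$ let $O_nv$ be $\Omega v$ modulo $y^n$. After a
rescaling of its rows, $O_n$ is the matrix of Okada whose determinant is
evaluated in \cite{kkz}.

\begin{lem}
\label{okada}
\begin{enumerate}
\item[(a)] $\det O_n\doteq T_n^2$.
\item[(b)] $\dim\ker K_n\ge\dim\ker O_n$.
\item[(c)] Suppose that $v\in W_n$ and $O_nv=c\,y^{n-1}$. Then
$L(v)^2=4q^{n-2}c\,v_{n-1}$, where $v_{n-1}$ is the coefficient of $y^{n-1}$ in
$v$.
\end{enumerate}
\end{lem}

{\it Proof.} The matrix $C=U+uu^t$ is multiplication by $(1-y)/(1+y)$, and
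$C^t=2uu^t-C$. With $w=\binom{u}{u}$ we have
$$
K_n+ww^t=\begin{pmatrix}C&B+2uu^t\\-B^t&C^t\end{pmatrix}.
$$
Since $K_n$ is alternating of even order, this matrix has the same determinant
as $K_n$.

Let $\Lambda f=qf(qy)$. For every polynomial $\psi$ of degree less than $n-1$
we claim that
\begin{gather}
B^t\sigma_1\psi=-yB^t\psi,\label{id1}\\
B\big((1+y)B^t\psi\big)\equiv\Lambda A(y\psi)\pmod{y^n},\label{id2}\\
A(y\psi)=-q\sigma_0A\sigma_1\psi.\label{id3}
\end{gather}
Indeed, $B^ty^j=q^{j+1}(-qy;q)_j$ by the $q$-binomial theorem, and this gives
\eqref{id1}. For $\psi=y^j$, the coefficient of $y^i$ on the left of
\eqref{id2} is
$$
q^{i+j+2}\sum_kq^{k^2}\qb{i}{k}\qb{j+1}{k}=q^{i+j+2}\qb{i+j+1}{i}
$$
by the $q$-Chu-Vandermonde identity. This agrees with the right side, because
$Ay^{j+1}=q^{j+1}/(y;q)_{j+2}$. Identity \eqref{id3} follows from
Lemma~\ref{rotation} and $\sigma_1^{-1}=-q\sigma_0\sigma_2$.

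By \eqref{id3}, the polynomials $\sigma_1\psi$ lie in $W_n$. Together with
$v_0=1-q/(3y)$ they span $W_n$. Define a linear map $X(v)=\binom{\xi}{\eta}$ on
$W_n$ by
$$
X(\sigma_1\psi)=\binom{(1+\sigma_1)\psi}{-(1+y)B^t\psi},\qquad
X(v_0)=\binom{1}{q}.
$$
The map $v\mapsto\xi$ preserves leading terms. Let
$\Gamma=\Lambda\circ(1+y/q)^{-1}$. This is a lower triangular matrix with
diagonal $q,q^2,\dots,q^n$, and $\Gamma^{-1}C\xi\equiv\sigma_1\xi$. We show that
\begin{equation}
\label{link}
(K_n+ww^t)X(v)=\binom{\Gamma O_nv}{0},\qquad w^tX(v)=\frac q2\,L(v).
\end{equation}

First let $v=\sigma_1\psi$. Then $u^t\eta=\eta(-1)=0$. The lower component is
$-B^t\xi-C\eta$, which vanishes by \eqref{id1}. By \eqref{id2} and \eqref{id3},
the image of the upper component under $\Gamma^{-1}$ is
$$
\sigma_1\xi-(1+y/q)A(y\psi)=(1+\sigma_1)v+(1+q\sigma_0)Av .
$$
Also $L(v)=(\sigma_1\xi)(-q)=2q^{-1}\xi(-1)$. Now let $v=v_0$. The lower
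component is $-q+q=0$, and the image of the upper component under
$\Gamma^{-1}$ is
$$
\sigma_11+\frac{q+y}{1-y}+2=\Omega v_0 .
$$
Also $L(v_0)=2q^{-1}(1+q)$. This proves \eqref{link}.

Complete the image of $X$ to a basis by the last $n$ unit vectors. Then
\eqref{link} gives $\det K_n=\det\Gamma\,\det O_n\,\det C^t$, which is (a).
Multiplying \eqref{link} by $X(v)^t$ gives
$$
\big(w^tX(v)\big)^2=\xi^t\,\Gamma O_nv ,
$$
and (c) follows. If $O_nv=0$, the same equation gives $w^tX(v)=0$, and then
$K_nX(v)=0$. As $X$ is injective, (b) follows. \qed

\medskip

We come to the hidden symmetry. The operator $1+\sigma_1$ raises $\gamma$ by
exactly one, so it is injective. Let $M'$ be the space of all $g\in M$ such
that $(1+q\sigma_0)Ag\in(1+\sigma_1)M$. For $g\in M'$ we define $\Theta g$ by
\begin{equation}
\label{theta}
(1+\sigma_1)\,\Theta g=(1+q\sigma_0)Ag .
\end{equation}
Thus $\Omega=(1+\sigma_1)(1+\Theta)$ on $M'$.

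\begin{lem}
\label{symmetry}
The operator $\Theta$ maps $M'$ to itself and $\Theta^3=-1$. For $g\in M'$ we
have
\begin{gather}
\Theta^2g=A\big(\sigma_0^{-1}\Theta g+q\sigma_2Ag\big),\label{square}\\
\beta(g)\le\alpha(\Theta g)-1,\qquad\gamma(\Theta g)=\alpha(g)-1.\label{orders}
\end{gather}
\end{lem}

{\it Proof.} Put $x=Ag$, $z=\Theta g$ and $h=\sigma_0^{-1}z+q\sigma_2x$, so that
$(1+\sigma_1)z=(1+q\sigma_0)x$. By \eqref{torus} we have
$q\sigma_2\sigma_1=q^2\sigma_1\sigma_2=-\sigma_0^{-1}$, and therefore
\begin{align*}
(1+\sigma_0)h&=(1+\sigma_0^{-1})z+q\sigma_2(1+q\sigma_0)x\\
&=(1+\sigma_0^{-1})z+q\sigma_2(1+\sigma_1)z=(1+q\sigma_2)z,\\
(1+q\sigma_1)h&=\sigma_0^{-1}(1+\sigma_1)z+q\sigma_2x-\sigma_0^{-1}x=q(1+\sigma_2)x .
\end{align*}
Applying $A$ to the first identity gives $(1+\sigma_1)Ah=(1+q\sigma_0)Az$. So
$z\in M'$ and $\Theta z=Ah$, which is \eqref{square}. Applying $A^2$ to the
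second identity gives
$$
(1+q\sigma_0)A(Ah)=q(1+\sigma_1)A^3g=-(1+\sigma_1)g .
$$
So $\Theta^3g=-g$. To get \eqref{orders}, compare the two sides of
\eqref{theta} at $y=0$ and at $y=\infty$, and use Lemma~\ref{rotation}. \qed

\section{$T_nT_{n-1}/(-q;q)_{n-1}$ is a determinant of $1+\Theta$}
\label{determinant}

Let $n\ge1$, and let $V_n$ be the kernel of $L$ on $M(1,0,n)$. By \eqref{three}
it has the basis $y^i+\frac q3L(y^i)y^{-1}$, $0\le i<n$. If $v\in V_n$, then
$x=(1+q/y)^{-1}(1+\sigma_1)v$ is a Laurent polynomial and
$v=\Theta(A^{-1}x)$. By Lemma~\ref{symmetry} we have $v\in M'$ and
$$
\Theta v=A(\sigma_0^{-1}v+q\sigma_2x).
$$
In particular $\alpha(\Theta v)\le1$. Let $D_n$ be the $n\times n$ matrix that
sends $v\in V_n$ to the coefficients of $y^{-1},\dots,y^{n-2}$ in the expansion
of $v+\Theta v$ at $0$. The last formula shows that the entries of $D_n$ lie in
$\Q[q,q^{-1}]$, and that the construction commutes with specializing $q$.

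\begin{lem}
\label{product}
$T_nT_{n-1}\doteq(-q;q)_{n-1}\det D_n$, where $T_0=1$.
\end{lem}

{\it Proof.} Let $q$ be an indeterminate. Let $\widehat O_n$ be the matrix that
sends $v\in M(1,0,n)$ to the coefficients of $y^{-1},\dots,y^{n-1}$ in
$\Omega v$. By \eqref{three} and Lemma~\ref{okada}(a), we have
$\det\widehat O_n\doteq3T_n^2$. Let $v$ be the vector of cofactors of the last
row of $\widehat O_n$. Then
$$
v\in W_n,\qquad O_nv=\det\widehat O_n\cdot y^{n-1},\qquad
v_{n-1}=\det\widehat O_{n-1}.
$$
Lemma~\ref{okada}(c) gives $L(v)\doteq6\,T_nT_{n-1}$.

On the other hand, $L(v)$ is the determinant of $\widehat O_n$ with the last
row replaced by $L$. We compute it in the basis formed by $y^{-1}$ and the
basis of $V_n$. On $V_n$ we have $\Omega=(1+\sigma_1)(1+\Theta)$. On the
coefficients of $y^{-1},\dots,y^{n-2}$, the operator $1+\sigma_1$ is triangular
with diagonal $2,1+q^{-1},\dots,1+q^{1-n}$. Hence
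$L(v)\doteq3\cdot2\,(-q;q)_{n-1}\det D_n$. \qed

\section{Exploring the zeros at roots of unity}
\label{zeros}

In the next two lemmas, $q\in\C$ is a primitive $d$-th root of unity, $d\ge2$,
and $Y=y^d$. Since $(y;q)_{l+d}=(1-Y)(y;q)_l$, the space $M$ is a module over
$\C[Y,Y^{-1},(1-Y)^{-1}]$. The $\sigma_i$ commute with $Y$, and
$A(Yf)=(1-Y)^{-1}Af$ by Lemma~\ref{rotation}. Therefore $M'$ is a submodule, and
\begin{equation}
\label{semilinear}
\Theta\big(P(Y)g\big)=P\Big(\frac1{1-Y}\Big)\,\Theta g .
\end{equation}
The space in which the second factor of our kernel vectors will vary is
$$
N_e=\{g\in M'\cap M(e+1,e,e-d):\Theta g=(1-Y)g\}.
$$
Put $\kappa(m)=p(m)+p(m-3)$. For $m=0,1,2$ its values are $1,0,1$, and
$\kappa(m+3)=\kappa(m)+1$ for $m\ge0$.

\begin{lem}
\label{eigen}
\begin{enumerate}
\item[(a)] For every $e\ge1$ there is $g\in M'\cap M(e+1,e,e)$ with
$\Theta g=-g$ and $\alpha(g)=e+1$.
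\item[(b)] For every $e\ge0$ we have $\dim N_e\ge\kappa(3e-d-1)$.
\end{enumerate}
\end{lem}

{\it Proof.} Put $(\delta,\phi)=(0,1)$ in case (a), and
$(\delta,\phi)=(d,-(1-Y)^{-1})$ in case (b). Let $\Psi=\phi\,\Theta$. In both
cases we are looking for solutions of $\Psi g=-g$, and $\Psi^3=-1$ by
Lemma~\ref{symmetry} and \eqref{semilinear}. Let
$$
G_e=M(e+1,e,e-\delta),\qquad H_e=\{g\in M'\cap G_e:\Psi g\in G_e\}.
$$
By \eqref{orders} we have $\beta(g)\le\alpha(\Psi g)-1$ and
$\gamma(\Psi g)=\alpha(g)-1-\delta$. It follows that
\begin{equation}
\label{invariant}
H_e=\{g\in M':\alpha(\Psi^ig)\le e+1\text{ for }i=0,1,2\}.
\end{equation}
In particular $H_e$ is stable under $\Psi$.

Let $h=3e-\delta\ge0$, $t=q^e$ and $x=y/q$. The elements of $G_e$ are the
functions $g=f(x)E_{-e-1,e}$, where $f=\sum f_jx^j$ is a polynomial of degree
at most $h$. For such $g$,
\begin{equation}
\label{left}
(1+\sigma_1)g=\big(f(x)+t(1-tx)f(x/q)\big)E_{-e-1,e}.
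\end{equation}
Lemma~\ref{rotation} gives $\phi AG_e=yG_e$. Hence $(1+q\sigma_0)\phi A$ maps
$H_e$ bijectively onto the intersection of $(1+x)G_e$ and $(1+\sigma_1)G_e$.
These are two hyperplanes in $M(e+1,e,e+1-\delta)$, a space of dimension $h+2$.
If they coincide, the first factor on the right of \eqref{left} vanishes at
$x=-1$ for every $f$. For $f=1$ this says $t(1+t)=-1$, which is false if $e=0$.
If $h\ge1$, we can also take $f=x$ and get $t(1+t)=-q$, contrary to $q\ne1$. So
$\dim H_e=h$ whenever $h\ge1$, and also for $e=\delta=0$.

Consequently $\dim H_e/H_{e-1}=3$ for all $e\ge1$ in case (a), and for $h\ge4$
in case (b). Send $g\in H_e$ to the coefficients of $y^{-e-1}$ in $g$, $\Psi g$
and $\Psi^2g$. By \eqref{invariant} this map has kernel $H_{e-1}$, so it is
onto $\C^3$. If $g$ is sent to $(1,0,0)$, then $g'=g-\Psi g+\Psi^2g$ satisfies
$\Psi g'=-g'$ and $\alpha(g')=e+1$. This proves (a). It also shows that
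$\dim N_e\ge\dim N_{e-1}+1$ for $h\ge4$.

It remains to find a non-zero element of $N_e$ for $h=1$ and for $h=3$. When
$h$ is odd, exactly one of $e$ and $d$ is even, and so $(-1)^eq^{ed/2}=1$. This
gives $c_{j-e-1,e}=q^{j-1}t^{(h-1)/2-j}$. The condition $g\in N_e$ reads
$(1+\sigma_1)g=(1+q\sigma_0)(1-Y)^{-1}Ag$, and in terms of $f$ it becomes
$$
f(x)+t(1-tx)f(x/q)=(1+x)\sum_{j=0}^hf_j\,t^{(h-1)/2-j}\,(tx;q^{-1})_{h-j}.
$$
If $h=1$, then $t^3=q$. For $f=1+t^2x$, both sides equal $(1+x)(1+t-tx)$. If
$h=3$, then $\omega=t/q=q^{d/3}$ is a primitive cube root of unity. For
$f=1+(q-\omega)x(1-tx)+t^2x^3$, both sides equal
$$
(1+x)\big(1+(1-tx)(t+qx+x^2)\big).\qed
$$

\begin{lem}
\label{vectors}
Let $n=ad+r\ge1$ with $0\le r<d$, and let $0\le e\le r$. There is a non-zero
rational function $\Pi(Y)$, of order at least $a+1$ at $Y=0$, with the
following property. For every $g\in N_e$ there is $v\in V_n$ such that
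$$
v+\Theta v=\Pi\,g,\qquad\text{and hence}\qquad\Omega v=\Pi\,(1+\sigma_1)g .
$$
Linearly independent $g$'s give linearly independent $v$'s.
\end{lem}

{\it Proof.} Choose a polynomial $P\ne0$ of degree at most $a+1$ such that
$$
\Pi(Y)=P(Y)+(1-Y)P\Big(\frac1{1-Y}\Big)
$$
has order at least $a+1$ at $0$. This is possible, as there are $a+2$ unknowns
and $a+1$ conditions. If $\deg P\ge2$, then $\Pi$ has a pole at $1$. If
$P=p_0+p_1Y$, then $\Pi=2p_0+p_1+(p_1-p_0)Y$. In both cases $\Pi\ne0$.

By \eqref{semilinear} we have $(1+\Theta)(Pg)=\Pi g$. Moreover
$\alpha(Pg)\le e+1$ and $\gamma(Pg)\le(a+1)d+e-d\le n$. Subtract from $Pg$
suitable multiples of the elements given by Lemma~\ref{eigen}(a) for
$e,e-1,\dots,1$. We obtain $v\in M'$ with
$$
\alpha(v)\le1,\qquad\gamma(v)\le n,\qquad v+\Theta v=\Pi g .
$$
The function $\Pi g$ has no pole at $0$, so $\alpha(\Theta v)\le1$. By
\eqref{orders} we get $\beta(v)\le0$, that is, $v\in M(1,0,n)$. In the same way,
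$x=A\Theta^{-1}v$ satisfies
$\beta(x)=\gamma(\Theta^2v)=\alpha(\Theta v)-1\le0$. So $x$ is a Laurent
polynomial, and $(1+\sigma_1)v=(1+q/y)x$ vanishes at $y=-q$. Thus $v\in V_n$.
The last assertion holds because $\Pi\ne0$. \qed

\medskip

Let $\|n\|$ be the distance from $n$ to the nearest multiple of $d$, and put
$k_d(e)=\kappa(3e-d-1)$. The second assertion of the next theorem is the result
of Koutschan, Kauers and Zeilberger \cite{kkz}.

\begin{theo}
\label{formula}
For $n\ge1$ we have
\begin{equation}
\label{pair}
T_nT_{n-1}=(-q;q)_{n-1}\prod_{d\ge2}\Phi_d^{\,k_d(\|n\|)},
\end{equation}
and $T_n$ is given by \eqref{qtspp}.
\end{theo}

{\it Proof.} Apply Lemma~\ref{vectors} with $e=\|n\|=\min(r,d-r)$. Then $\Pi g$
has order at least $(a+1)d-e-1\ge n-1$ at $y=0$, so $v$ lies in the kernel of
$D_n$. By Lemma~\ref{eigen}(b), the corank of $D_n$ modulo $\Phi_d$ is at least
$k_d(\|n\|)$. By Lemma~\ref{product}, the right side of \eqref{pair} divides
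the left side.

Let $P_n$ denote the product in \eqref{qtspp}. We claim that the right side of
\eqref{pair} is $P_nP_{n-1}$. Put $Q_0=1$ and $Q_n=P_nP_{n-1}/(-q;q)_{n-1}$.
From
\begin{equation}
\label{ratio}
\frac{P_n}{P_{n-1}}=\prod_{i=1}^n\frac{[n+2i-1]}{[n+i-1]}
\end{equation}
we get
$$
\frac{Q_{j+1}}{Q_j}=\frac{[3j+2]\,[3j]!\,[j]!}{[2j+1]!\,[2j]!}.
$$
Write $\chi$ for the truth value of a statement. The exponent of $\Phi_d$ in
the last quotient is
$$
\varepsilon_j=\chi(d\mid3j+2)+\Big\lfloor\frac{3j}d\Big\rfloor
+\Big\lfloor\frac jd\Big\rfloor-\Big\lfloor\frac{2j+1}d\Big\rfloor
-\Big\lfloor\frac{2j}d\Big\rfloor .
$$
We have to show that $\varepsilon_j=k_d(\|j+1\|)-k_d(\|j\|)$. Both sides have
period $d$, so let $0\le j<d$. Note that
$$
k_d(e+1)-k_d(e)=\chi(3e+2=d)+\chi(3e\ge d).
$$
\begin{itemize}
\item If $2j+1<d$, then $\|j\|=j$, $\|j+1\|=j+1$ and
$\varepsilon_j=\chi(3j+2=d)+\chi(3j\ge d)$.
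\item If $2j+1=d$, then $\|j\|=\|j+1\|$ and $\varepsilon_j=0$.
\item If $2j\ge d$, put $e=d-1-j$. Then $\|j\|=e+1$, $\|j+1\|=e$ and
$\varepsilon_j=\chi(3e+1=d)-\chi(3e+2\ge d)$.
\end{itemize}
In each case we obtain the required value, and the claim follows.

Both $T_n$ and $P_n$ have degree $\binom{n+2}3$ and leading coefficient $1$. So
the divisibility is an equality, and $T_nT_{n-1}=P_nP_{n-1}$. Induction on $n$
gives $T_n=P_n$. \qed

\section{The Smith normal form over $\Q[q,q^{-1}]$}
\label{rational}

{\it Proof of Theorem~\ref{main}(a).} Fix $d\ge2$. Since $K_n$ is alternating,
its invariant factors come in equal pairs. Let $\lambda(n)$ be the partition
formed by the exponents of $\Phi_d$, one for each pair. We have to show that
$\lambda(n)=\lambda_d(n)$. We use the notation \eqref{data} and the elementary
fact that
\begin{equation}
\label{step}
p(m+3)=p(m)+\chi(m\text{ odd})\qquad\text{for }m\ge-3 .
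\end{equation}

\smallskip
{\it The size of $\lambda(n)$.} This is the exponent of $\Phi_d$ in $T_n$. Let
$b_n$ be the exponent of $\Phi_d$ in $(-q;q)_n$. It is $0$ for odd $d$, and it
is $a+\chi(r\ge d/2)$ for even $d$. We claim that
\begin{equation}
\label{size}
|\lambda(n)|=p(m_n)+\chi(n\text{ odd})\,b_n .
\end{equation}
This holds for $n=0$. By \eqref{pair} it suffices to check that the values of
the right side at $n$ and $n-1$ add up to $b_{n-1}+k_d(\|n\|)$. If $r\ne d/2$,
then $b_n=b_{n-1}$. For $r=0$ the other terms vanish, and for $r\ne0,d/2$ we
have $\{e_n,e_{n-1}\}=\{\|n\|,\|n\|-1\}$, so the definition of $\kappa$
applies. If $r=d/2$, then $b_n=b_{n-1}+1$ and $m_n=m_{n-1}=d/2-4$, which has
the parity of $n$. In this case \eqref{step} gives
$k_d(\|n\|)=2p(m_n)+\chi(n\text{ odd})$, as required.

\smallskip
{\it The length of $\lambda(n)$.} This is half the corank of $K_n$ modulo
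$\Phi_d$. Apply Lemma~\ref{vectors} with $e=e_n$. Then $\Omega v$ has order at
least $(a+1)d-e_n-1\ge n$ at $0$, so $v\in\ker O_n$. By Lemma~\ref{okada}(b)
and Lemma~\ref{eigen}(b), the corank is at least $\kappa(m_n)\ge2p-1$. Being
even, it is at least $2p$. So $\lambda(n)$ has at least $p$ parts. If $n$ is
even or $d$ is odd, then \eqref{size} forces $\lambda(n)=(1^p)$.

\smallskip
{\it The case of odd $n$ and even $d$.} Localize $\Q[q,q^{-1}]$ at $\Phi_d$, and
call the resulting ring $\cO$. Twice the number of parts of $\lambda(n)$ that
exceed $j$ is the minimal number of generators of the image of
$\Phi_d^{\,j}K_n^{-1}\cO^{2n}$ in $(\Q(q)/\cO)^{2n}$. Now $K_{n-1}$ is a
principal submatrix of $K_n$, so $K_n^{-1}$ differs from $K_{n-1}^{-1}$, padded
with zeros, by a matrix of rank two. Hence the numbers of parts exceeding $j$
in $\lambda(n)$ and in $\lambda(n-1)$ differ by at most one. The same holds for
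$\lambda(n)$ and $\lambda(n+1)$. Taking $j=1$, we see that $\lambda(n)$ has at
most one part greater than $1$. It is therefore determined by its size and its
length. Taking $j=0$ gives upper bounds for the length.

Let $r<d/2$. Then $m_n$ is even, $m_{n-1}=m_n-3$, and the size is $p+a$. The
length is at least $p$ and at most $1+p(m_n-3)=\max(p,1)$. This gives the
second and third line in the definition of $\lambda_d(n)$.

Let $r\ge d/2$. Then $m_n$ is odd, $p(m_{n+1})=p(m_n-3)=p$, and the size is
$p+a+1$. The length is at most $p+1$, and we must show that equality holds.
This is clear for $p=0$, so let $p>0$. By Lemma~\ref{eigen}(b),
$$
\dim N_{d/2}\ge\kappa(m_n)+d/2-e_n=2p+d/2-e_n .
$$
For $g\in N_{d/2}$, the coefficient of $y^{-d/2-1}$ in $(1+\sigma_1)g$ has the
factor $1+q^{d/2}=0$. So the requirement $\alpha((1+\sigma_1)g)\le e_n+1$
amounts to only $d/2-e_n-1$ linear conditions, and it holds on a subspace of
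dimension at least $2p+1$. For $g$ in this subspace, Lemma~\ref{vectors} with
$e=d/2$ again yields $v\in\ker O_n$. Thus the corank of $K_n$ is at least
$2p+1$, and $\lambda(n)$ has at least $p+1$ parts. \qed

\section{Extension of the method to integer coefficients}
\label{integral}

Over $R=\Z[q,q^{-1}]$, different cyclotomic polynomials interact. If $d<D$, then
$\Phi_d$ and $\Phi_D$ lie in a common maximal ideal only when $D/d$ is a power
of a prime. In particular $d$ then divides $D$. We control this interaction by
letting the size of the matrix vary.

For integers $j_0,j_1$ with $j_1-j_0\ge2$, the {\it tent} on $[j_0,j_1]$ is the
function $j\mapsto\min(j-j_0,j_1-j)_+$. Let $\cO$ be the localization of $R$ at
a maximal ideal. In the next lemma $\pi$ ranges over the cyclotomic polynomials
in this ideal.

\begin{lem}
\label{tents}
Let $t\in\{1,2\}$. Let $S_0,S_1,\dots$ be a finite or infinite sequence of
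matrices over $\cO$, where $S_j$ has order $tj$ and is the upper left block of
$S_{j+1}$. If $t=2$, assume that they are alternating. For each $\pi$ let
$\mu_\pi$ be a sum of tents on intervals that lie in the range of indices and
have disjoint interiors. Suppose that
\begin{enumerate}
\item[(i)] $\det S_j$ is a unit times the finite product
$\prod_\pi\pi^{t\mu_\pi(j)}$;
\item[(ii)] $S_j$ has corank $t\mu_\pi(j)$ over the fraction field of $\cO/\pi$;
\item[(iii)] any two of the intervals are nested or have disjoint interiors.
\end{enumerate}
Then $\coker S_j\cong\bigoplus_{i\ge1}(\cO/F_i)^t$, where $F_i$ is the product
of all $\pi$ with $\mu_\pi(j)\ge i$.
\end{lem}

{\it Proof.} We use induction on the number of intervals that contain $j$ in
their interior. If there is none, $S_j$ is invertible. Otherwise let
$[j_0,j_1]$ be a longest one, and let it belong to $\pi$. By (iii), neither
$j_0$ nor $j_1$ is interior to any interval. So $S_{j_0}$ and $S_{j_1}$ are
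invertible. Passing to the Schur complements of $S_{j_0}$ does not change
cokernels. We may therefore assume that the whole range of indices is our
interval $[0,l]$, and that $S=S_l$ is invertible.

Let $h=\lfloor l/2\rfloor$. By (ii) we have $S_h\equiv0$ modulo $\pi$. We
arrange that the upper left $x\times x'$ block of $S$ vanishes modulo $\pi$,
where $x,x'\ge th$ and $x+x'=tl$, and where $x=x'$ if $t=2$. For even $l$ take
$x=x'=th$. For odd $l$, the matrix $S_{h+1}$ has rank $t$ modulo $\pi$, so the
ranks of its two off-diagonal blocks add up to at most $t$. If $t=1$, one of
these blocks vanishes, which is what we need. If $t=2$, both have rank at most
one. As $\cO/\pi$ is a discrete valuation ring, a change of basis in the
coordinates $2h+1,2h+2$ makes the first column of the upper block vanish modulo
$\pi$. We apply it to rows and columns alike, and take $x=x'=2h+1$.

Now put
$$
S'=\diag(\pi^{-1}I_x,\,I_{x'})\;S\;\diag(I_{x'},\,\pi I_x).
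$$
This matrix has entries in $\cO$, and it is alternating if $t=2$. Its upper
left blocks satisfy $\det S'_i=\pi^{-t\min(i,l-i)}\det S_i$, and their coranks
modulo the other cyclotomic polynomials are unchanged. So the $S'_i$ satisfy
the hypotheses with our tent removed, and $\coker S'_j$ is known by induction.

If $j\le h$, put $Z=S_j$ and $Z'=S'_j$. If $j>h$, let $Z$ and $Z'$ be the lower
right blocks of order $t(l-j)$ of $S^{-1}$ and of $(S')^{-1}$. In the second
case, too, we have $\coker Z\cong\coker S_j$ and $\coker Z'\cong\coker S'_j$.
Indeed, $\coker S_j$ is the quotient of $\cO^{tl}$ by the first $tj$ columns of
$S$ and the last $t(l-j)$ unit vectors, and $S^{-1}$ turns this quotient into
$\coker Z$. In both cases $Z=\pi Z'$, and $Z$ has order $t\mu_\pi(j)$. Over a
local ring, square matrices of the same order with isomorphic cokernels are
equivalent. Hence $Z'$ is equivalent to the diagonal matrix given by the
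induction hypothesis. Multiplication by $\pi$ gives the assertion. \qed

\medskip

In our applications, (iii) follows from the condition
\begin{equation}
\label{ends}
\parbox{0.8\textwidth}{if $d$ divides $D$, then no endpoint of an interval of
$\Phi_D$ is interior to an interval of $\Phi_d$.}
\end{equation}

\medskip

{\it Proof of Theorem~\ref{box}.} Apply Lemma~\ref{tents} with $t=1$ to
$$
S_j=H(a-c+j,\,b+c-j,\,j),\qquad0\le j\le b+c .
$$
Conditions (i) and (ii) were shown in Section~\ref{example}. Mark the indices
$j$ at which one of the three sides, or their sum, is divisible by $d$. Both
ends of the range are marked, and $\mu_d$ vanishes at every marked index. Each
of the four quantities changes by $\pm1$ when $j$ grows by one. By the
description of $\mu_d$ as a distance, between two consecutive marked indices it
is either zero or the tent on that interval. An index that is marked for $D$ is
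also marked for every divisor of $D$, and this gives \eqref{ends}. For the last
statement of the theorem, localize at $(\ell,q-1)$ for each prime $\ell$ and
put $q=1$. \qed

\medskip

For the passage from local to global we need two facts from commutative
algebra. The first is Serre's splitting theorem, in the form given in
\cite[Ch.~IV, \S2]{bass}: if a finitely generated module over a Noetherian ring
of dimension one has a free direct summand of rank two after localization at
each maximal ideal, then it has a free direct summand of rank one. The second
is that finitely generated modules over a Noetherian local ring can be
cancelled from direct sums \cite{evans}.

\medskip

{\it Proof of Theorem~\ref{main}(b).} For $n=2j$, the lower right block $-U$ of
$K_n$ has determinant $1$. Its Schur complement $S_j$ is an alternating matrix
of order $n$ over $R$, with the same cokernel as $K_n$. Delete from $K_{n+2}$
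the indices $n$ and $n+1$ of the first block. Outside the last two rows, the
last two columns of the remaining matrix are negatives of each other, because
$B$ is lower triangular. So the Schur complement of its last $2\times2$ block
is $K_n$. By the transitivity of Schur complements, $S_j$ is the upper left
block of $S_{j+1}$.

By Theorem~\ref{formula} and part (a), conditions (i) and (ii) of
Lemma~\ref{tents} hold with $t=2$ and $\mu_{\Phi_d}(j)=p(m_{2j})$. To see the
tents, let
$$
\tilde p(m)=\lfloor m/6\rfloor+\chi(m\not\equiv1\bmod6),\qquad m\in\Z .
$$
Then $p=\tilde p_+$, $\tilde p(m+6)=\tilde p(m)+1$ and
$\tilde p(m+3)\ge\tilde p(m)$. The set of zeros of $\tilde p$ is
$\mathcal Z=\{-6,-4,-3,-2,-1,1\}$, and it is stable under $m\mapsto-5-m$. For
each $a\ge0$ put
$$
m^+=3(n-ad)-d-1,\qquad m^-=d-5-m^+ .
$$
As a function of $j=n/2$, the expression $\min(\tilde p(m^+),\tilde p(m^-))_+$
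is a tent or zero. It is positive only if $m^\pm\ge0$, which forces
$ad<n<(a+1)d$. If $ad\le n<(a+1)d$, then $m_n=\min(m^+,m^-)$, and since
$m^+\equiv m^-$ modulo $3$ the expression equals $p(m_n)$. Thus $\mu_{\Phi_d}$
is the sum of these tents over all $a$.

We check \eqref{ends}. If $n/2$ is an endpoint of an interval of $\Phi_D$, then
$3n-1$ is congruent to an element of $\mathcal Z$ modulo $D$, and hence modulo
$d$. Suppose that $n/2$ is interior to an interval of $\Phi_d$. Then the
corresponding $m^+$ and $m^-$ are non-negative and lie outside $\mathcal Z$. In
particular $d\ge5$. The residue class of $3n-1$ modulo $d$ consists of $m^+$,
of $m^+-d=-5-m^-$, and of numbers that are at least $5$ or at most $-10$. None
of them lies in $\mathcal Z$, a contradiction. The case $D=d$ shows that the
intervals of $\Phi_d$ have disjoint interiors. So Lemma~\ref{tents} applies,
and $\mathcal C=\coker K_n$ is isomorphic to $\bigoplus_i(R/f_i)^2$ after
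localization at any maximal ideal.

Finally, $\langle x,z\rangle=x^tK_n^{-1}z$ is an alternating form on
$\mathcal C$ with values in $\Q(q)/R$. It is perfect, in the sense that it
identifies $\mathcal C$ with $\operatorname{Hom}(\mathcal C,\Q(q)/R)$. If
$f_1=1$, then $\mathcal C=0$. Otherwise $\mathcal C$ is a module over the
one-dimensional ring $R/f_1$. By Serre's theorem there are $x\in\mathcal C$ and
a linear map $\mathcal C\to R/f_1$ that sends $x$ to $1$. Since the form is
perfect, there is $z$ with $\langle x,z\rangle=1/f_1$. Then $x$ and $z$ span a
copy of $(R/f_1)^2$, and $\mathcal C$ is the direct sum of this copy and its
orthogonal complement. The form is perfect on the complement. By cancellation,
the complement is locally isomorphic to $\bigoplus_{i\ge2}(R/f_i)^2$. Repeating
the argument completes the proof. \qed

\section{A closing remark}
\label{final}

At the end of \cite{fischer}, Fischer observed a factorization of the number of
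column-strict plane partitions with parts in $\{1,\dots,n\}$ and at most $n-1$
columns. It is the number of TSPPs in the box of side $n-1$ times the number of
alternating sign matrices of order $n$. She pointed out what a bijective proof
would achieve. The factorization also holds for generating functions. With the
Bender-Knuth product on the left, we have
$$
\prod_{1\le i\le j\le n}\frac{[n+i+j-2]}{[i+j-1]}
=T_{n-1}\prod_{j=0}^{n-1}\frac{[3j+1]!}{[n+j]!}.
$$
To see this, compare the quotients of consecutive values and use \eqref{ratio}.
The last product is the generating function of descending plane partitions with
parts at most $n$ \cite{mrr}. One may therefore ask for a weight-preserving
bijection, with descending plane partitions in place of alternating sign
matrices. Our method does not provide one.

\end{document}
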